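# Reachability in Every Fixed Petri Net Is in PSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petri nets are a basic model of concurrency that includes population protocols. Their reachability problem is Ackermann-complete, but in the hardness proofs the net grows with the input. Draghici, Haase and Ryzhikov studied the problem for a fixed net, where the input is a pair of markings written in binary, and found a net for which it is PSPACE-hard. The matching upper bound, which would follow from a conjecture of Jecker, was left open. The general upper bounds are not even elementary.

In this paper we prove that reachability is in PSPACE for every fixed Petri net. We show that if one marking is reachable from another and both have at most $N$ tokens, then it is reachable in $2^{(\log N)^{O(1)}}$ steps, where the exponent depends only on the net. The bound persists when the run must spell a given word of length at most $N$. Hence every Petri net language, even with hidden transitions, is decidable in polylogarithmic space. The proof cuts a run into a constant number of zones and turns a small solution of their flow equation back into a run.

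## 1 Introduction

Petri nets, or equivalently vector addition systems with states (VASS), consist of finitely many counters that can be incremented and decremented but not tested for zero. They model concurrent programs, chemical reaction networks and population protocols. The *reachability problem* asks whether a net can move from one given marking to another. It is decidable [15, 16, 21] and Ackermann-complete [4, 18, 20].

Often a single net is studied on infinitely many inputs. This leads to the *fixed-net reachability problem*, whose input consists only of two markings in binary. Jecker [14] conjectured that in every fixed net the length of a shortest run is linear in the number of tokens of its two end markings. This would place the problem in PSPACE. Draghici, Haase and Ryzhikov [6] constructed a fixed VASS with five counters for which the problem is PSPACE-hard, and left the upper bound open.

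The known general upper bounds come from fixing the number of counters. Reachability is in PSPACE for two counters [2], elementary for three [3], and in the class $\mathbf F_d$ of the fast-growing hierarchy for $d\ge 3$ counters [9, 20]. This route cannot give an elementary bound for all fixed nets, since the problem is Tower-hard for eight counters [5]. Leroux [17] proved a linear bound on shortest runs when the two markings are reachable from each other. To our knowledge, no elementary bound valid for every fixed net was known.

We prove that shortest runs in a fixed net have quasi-polynomial length. This gives membership in PSPACE, and so matches the lower bound of [6]. We do not prove the linear bound conjectured by Jecker.

We share the use of the flow equation with the method of Blondin, Esparza, Jaax and Meyer [1] for verifying a protocol on all inputs at once. They organize transitions into layers, and replace reachability by the flow equation together with conditions on initially empty siphons and finally empty traps. In their work this is an over-approximation. We make a description of this kind exact, by cutting a run into *zones* with three properties:

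- (a) *Few zones*: their number does not depend on the markings, so their flow equation has a fixed matrix.
- (b) *Few exceptions*: all but quasi-polynomially many steps belong to loops that occur in homogeneous solutions of this equation.
- (c) *Cheap filling*: places that are large in a zone can be filled with $B$ tokens in $O(B)$ steps at its start, and emptied at the same cost at its end.

Property (c) is a quantitative analogue of the siphon and trap conditions. Together, the three properties let us realize a small solution of the flow equation as a run.

Combining a flow equation with forward and backward pumping is the scheme of the classical decidability proofs [15, 16, 21], which Leroux and Schmitz recast in terms of ideals [19]. Our zones are the atoms of an ideal of words, in the sense of [8]. Lemma 12 is Rackoff's argument [22], and Lemma 3 uses the Steinitz lemma as in [7]. What differs from the classical scheme is that our zones need not be strongly connected. This keeps their number constant, but a zone may then contain no cycle that pumps its large places. The main new step is to establish (c) without such a cycle.

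Section 2 fixes notation and states the main theorem. Section 3 constructs the zones and proves (a) and (b). Section 4 proves (c), and Section 5 assembles the short run. Section 6 derives the complexity bounds, and Section 7 concludes. Three routine proofs are in the appendix.

## 2 Preliminaries

**Petri nets.** A *Petri net* has a finite set $P$ of places, a finite set $T$ of transitions, and vectors $\mathrm{pre}(t),\mathrm{post}(t)\in\mathbb N^P$ for every $t\in T$. Let $d=|P|$, and let $e\ge1$ bound all entries of these vectors. A *marking* is a vector $M\in\mathbb N^P$. A transition $t$ can fire at $M$ if $M\ge\mathrm{pre}(t)$, and leads to $M+\Delta(t)$, where $\Delta(t)=\mathrm{post}(t)-\mathrm{pre}(t)$.

For $\sigma\in T^*$, the *Parikh vector* $\Psi(\sigma)\in\mathbb N^T$ counts the occurrences of each transition. We extend $\Delta$ linearly to $\mathbb Z^T$ and write $\Delta(\sigma)$ for the *effect* $\Delta(\Psi(\sigma))$. Every run $M\xrightarrow{\sigma}M'$ satisfies the *flow equation* $M'=M+\Delta(\sigma)$. For vectors, $|\cdot|$ is the $\ell_1$-norm. Logarithms are to base 2.

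For $I\subseteq P$, a word is *$I$-firable* from a marking if it can be fired once the places outside $I$ are deleted. Firability can be checked place by place, and is preserved by adding tokens. We often use the following fact: a word $\sigma$ changes a place $c$ by at most $e|\sigma|$, and is $\{c\}$-firable whenever $c$ holds at least $e|\sigma|$ tokens.

Some transitions may be declared *visible*, and the others are *hidden*. The subsequence of visible transitions of $\sigma$ is $\mathrm{vis}(\sigma)$.

**Theorem 1.** *For every Petri net and every choice of visible transitions there is a constant $a$ with the following property. If $M\xrightarrow{\rho}M'$, then $M\xrightarrow{\sigma}M'$ for some $\sigma$ with $\mathrm{vis}(\sigma)=\mathrm{vis}(\rho)$ and*
$$|\sigma|\le 2^{(\log N)^a},\qquad\text{where } N=|M|+|M'|+|\mathrm{vis}(\rho)|+4 .$$

**Example 2.** Our running example is a variant of a net of Hopcroft and Pansiot [13]. It has control places $\mathit{up}_1,\mathit{up}_2,\mathit{dn}_1,\mathit{dn}_2$, a fuel place $f$, places $x,y$, and the transitions
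$$\begin{array}{lll}
t_1:\ \mathit{up}_1+x\to \mathit{up}_1+2y, & t_2:\ \mathit{up}_1\to \mathit{up}_2, & t_3:\ \mathit{up}_2+y\to \mathit{up}_2+x,\\
t_4:\ \mathit{up}_2+f\to \mathit{up}_1, & t_5:\ \mathit{up}_2\to \mathit{dn}_1, & t_6:\ \mathit{dn}_1+2x\to \mathit{dn}_1+y,\\
t_7:\ \mathit{dn}_1\to \mathit{dn}_2, & t_8:\ \mathit{dn}_2+y\to \mathit{dn}_2+x, & t_9:\ \mathit{dn}_2+f\to \mathit{dn}_1 .
\end{array}$$
There is a run from $\mathit{up}_1+x+2k\cdot f$ to $\mathit{dn}_2+x$ that doubles $x$ exactly $k+1$ times and then halves it as often. It produces exponentially many tokens. Yet no word that increases $x$ can be repeated forever, because returning to $\mathit{up}_1$ costs fuel.

**Small and huge quantities.** We prove Theorem 1 by contradiction. If it fails for a net, then for every $k$ there is a run $\rho_k$, with parameter $N_k$, that violates it for $a=k$. Only finitely many triples $(M,M',\mathrm{vis}(\rho))$ have a given parameter, so $N_k\to\infty$.

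Fix a non-principal ultrafilter on $\mathbb N$. Until the end of Section 5, all objects are sequences indexed by $k$, unless we call them *constant*. We omit the index. Every assertion is meant for a set of indices in the ultrafilter. In particular, an object with constantly many possible values may be assumed constant. The factors hidden by $O(\cdot)$ are constant.

A number is *small* if it is at most $2^{(\log N)^a}$ for some constant $a$, and *huge* otherwise. Sums and products of small numbers are small. So is $x^y$ if $x$ is small and $y\le(\log N)^{O(1)}$. To reach a contradiction, it suffices to find a run of small length with the same end markings and the same visible transitions as $\rho$.

A *time* is a position in $\rho$. We write $M_p$ for the marking at time $p$, and $\rho[p,q]$ for the factor between $p$ and $q$. A place is small or huge *on* $[p,q]$ according to its maximum on that interval.

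**Zero sums.** Let $v^-$ denote the negative part of a vector $v$.

**Lemma 3.** *Consider a finite multiset of vectors in $\mathbb Z^m$ with entries in $[-h,h]$, where $h\ge 1$. Let $v$ be its sum and let $Z=(2mh+1)^m$.*

- *(a) After discarding at most $Z|v|$ vectors, the multiset splits into groups of at most $Z$ vectors, each with sum $0$.*
- *(b) If $v(c)>Z|v^-|$, then some sub-multiset has a sum that is nonnegative, and positive in coordinate $c$.*

**Bridges.** We will replace parts of $\rho$ by words whose Parikh vectors are correct modulo a lattice.

**Definition 4.** A *frame* is a constant pair $(I,\Lambda)$, where $I\subseteq P$ and $\Lambda$ is a subgroup of $\mathbb Z^T$ whose elements vanish on visible transitions and have zero effect on $I$. The *class* of a time $p$ is the coset $\Psi(\rho[0,p])+\Lambda$. An interval is *thin* if the number of classes occurring in it is small. For $p\le q$, a *bridge from $p$ to $q$* is a word $w$ that is $I$-firable from $M_p$ and satisfies
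$$\Psi(w)-\Psi(\rho[p,q])\in\Lambda\qquad\text{and}\qquad \mathrm{vis}(w)=\mathrm{vis}(\rho[p,q]).$$

The class of $p$ determines $M_p$ on $I$. A bridge from $p$ to $q$ leads to $M_q$ on $I$, so bridges can be concatenated. Every word with Parikh vector in $\Lambda$ that is $I$-firable from $M_p$ is a bridge from $p$ to $p$. If at most $n$ classes occur in $[p,q]$, then deleting factors between times of equal class gives a bridge of length less than $n$. We call it a *short bridge*.

## 3 Cutting a run into zones

### 3.1 Recurrent intervals

The *level* of a number $x$ is the least $a\in\mathbb N$ with $x\le2^{(\log N)^a}$. The *letter* of time $p$ is the vector in $\mathbb N^{2d}$ that lists the entries of $M_p$ and their levels. The *trace* of $[p,q]$ is the word of letters of the times $p,\dots,q-1$. A word of vectors *dominates* $u_1\cdots u_m$ if it has a subsequence $u'_1\cdots u'_m$ with $u'_i\ge u_i$ for all $i$.

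**Definition 5.** Let $D\subseteq\mathbb N^{2d}$ be constant, nonempty and downward closed. An interval is *$D$-recurrent* if all letters of its trace lie in $D$ and its trace dominates every constant word over $D$.

If the level of a place is bounded in $D$, then the place is small on every $D$-recurrent interval. Otherwise it is huge on every $D$-recurrent interval.

**Lemma 6.**

- *(a) The run $\rho$ can be cut into a constant number of consecutive intervals, each of which is a single step or is $D$-recurrent for some $D$.*
- *(b) For every constant $m\ge 1$, a $D$-recurrent interval can be cut into $m$ consecutive $D$-recurrent intervals.*

*Proof.* We prove (a) here and (b) in the appendix. By Dickson's lemma, there is no infinite strictly descending chain of downward-closed subsets of $\mathbb N^{2d}$. We show by induction on $D$ that every interval whose trace has its letters in $D$ can be cut as claimed. The case $D=\mathbb N^{2d}$ then gives (a).

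There is nothing to do if the interval is empty or $D$-recurrent. Otherwise its trace does not dominate some constant word $u_1\cdots u_m$ over $D$. Match this word greedily from the left. This cuts the interval into fewer than $m$ matched steps and at most $m$ gaps. For each gap there is an $i$ such that all its letters lie in $D\setminus\{u:u\ge u_i\}$. This set is downward closed and strictly smaller than $D$, so the induction hypothesis applies to the gap. ∎

Fix such a decomposition, and call its intervals $[p_{j-1},p_j]$, for $1\le j\le z$, the *zones*. If zone $j$ is recurrent, let $D_j$ be its set of letters as in Definition 5. Let $I_j$ be the set of places that are small on zone $j$, and let $H_j$ be the set of places that are huge at time $p_j$. These sets are constant. We have $H_0=H_z=\emptyset$, and $I_j$ is disjoint from $H_{j-1}\cup H_j$.

### 3.2 The flow equation of the zones

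**Definition 7.** A *loop* of a recurrent zone $j$ is a word of hidden transitions that has zero effect on $I_j$ and is $I_j$-firable from the marking listed in some element of $D_j$. Single-step zones have no loops.

A *homogeneous solution* assigns to each zone $j$ a finite multiset $L_j$ of its loops, such that every partial sum
$$w_j=\sum_{i\le j}\ \sum_{\lambda\in L_i}\Delta(\lambda)$$
is nonnegative and vanishes outside $H_j$. A loop of zone $j$ is *free* if it occurs in $L_j$ for some homogeneous solution. We let $\Lambda_j$ be the subgroup of $\mathbb Z^T$ generated by the Parikh vectors of the free loops of zone $j$.

These notions depend only on constant data. So a homogeneous solution found for one index $k$ can be used for all others. Each $(I_j,\Lambda_j)$ is a frame.

**Example 8.** The runs of Example 2 split into three zones: the doubling phase, the step $t_5$, and the halving phase. The fuel place is small, and $H_1=H_2=\{x\}$. The multisets $L_1=\{t_1,t_3,t_3\}$, $L_2=\emptyset$ and $L_3=\{t_6,t_8\}$ form a homogeneous solution.

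**Proposition 9.**

- *(a) Every zone $j$ is thin for the frame $(I_j,\Lambda_j)$.*
- *(b) There is a constant homogeneous solution such that, for all $j$, the support of $w_j$ is $H_j$ and the Parikh vectors of the loops in $L_j$ generate $\Lambda_j$.*

*Proof.* Traverse a recurrent zone $j$, keeping track of the marking on $I_j$ and of the number of visible steps so far. This pair takes a small number of values. Whenever a value repeats on the current path, erase the resulting cycle. Every erased word is a loop of zone $j$ of small length, and the current path always has small length. In single-step zones we erase nothing.

We build a multiset of vectors in $(\mathbb Z^P)^z$.

- For each loop $\lambda$ erased in zone $j$, we take the vector with $\Delta(\lambda)$ in block $j$ and zeros elsewhere.
- For each $j$ and $c\in H_j$, we take $M_{p_j}(c)$ copies of the vector with $-1$ at position $c$ of block $j$ and $+1$ at position $c$ of block $j+1$.

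By the flow equation of zone $j$, block $j$ of the sum involves only the effect of the remaining path and the small entries of $M_{p_{j-1}}$ and $M_{p_j}$. So the sum has small norm. The dimension is constant and all entries are small. By Lemma 3(a), discarding a small number of vectors leaves a multiset with sum zero.

The remaining loops form a homogeneous solution, in which $w_j(c)$ is the number of remaining copies of the vector for $(j,c)$. For $c\in H_j$ this number is positive, because $M_{p_j}(c)$ is huge.

In particular, all but a small number of the erased loops are free. Hence the Parikh vector of each prefix of zone $j$ is congruent modulo $\Lambda_j$ to a vector of small norm, with one bound for all prefixes. This proves (a).

For (b), take the solution just constructed for one index $k$. Each $\Lambda_j$ is generated by finitely many free loops. For each of these, add a homogeneous solution containing it. ∎

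## 4 Filling places at linear cost

This section proves property (c).

**Proposition 10.** *Let $[p,q]$ be thin for a frame $(I,\Lambda)$, and let $U\subseteq P\setminus I$ be a set of places that are small at time $p$. Suppose that $[p,q]$ contains $|U|$ consecutive subintervals on each of which every place of $U$ is huge.*

*Then there are a constant $\gamma$ and a small $B_0$ such that, for every small $B\ge B_0$, some bridge from $p$ to $q$ has length at most $\gamma B$, is $U$-firable from $M_p$, and leaves at least $B$ tokens in each place of $U$.*

It matters that the length is linear in $B$. In Section 5 the effect of this bridge is compensated in a constant number of rounds, using only the $B$ tokens as a reserve.

### 4.1 The first places to become huge

Assume $U\neq\emptyset$. For a time $r$ between $p$ and the end of the first subinterval, let $S(r)$ be the set of places of $U$ that are huge on $[p,r]$. At the end of that subinterval we have $S(r)=U$. Choose $q_1$ such that $S=S(q_1)$ is nonempty and of least cardinality. Then $S(r)$ is either $\emptyset$ or $S$ for every $r\in[p,q_1]$. Call such an $r$ *early* if $S(r)=\emptyset$. The time $p$ is early.

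Let $I'=I\cup(U\setminus S)$, and let $\Lambda'$ consist of the elements of $\Lambda$ with zero effect on $U\setminus S$. The places of $U\setminus S$ are small on $[p,q_1]$, so this interval is thin for the frame $(I',\Lambda')$. In Sections 4.1 and 4.2, classes and bridges refer to this frame. Let $n\ge N$ be a small bound on the number of classes in $[p,q_1]$. Since $N\to\infty$, the number $n$ exceeds every constant.

**Observation 11.** *Let $r$ be early, let $\emptyset\ne R\subseteq S$, and let $K$ be small. Then there is a first time $r'\ge r$ at which some place of $R$ holds at least $K$ tokens, and $r'$ is early.*

Indeed, the places of $R$ are small on $[p,r]$ and huge on $[p,q_1]$, so $r'$ exists and $r'\le q_1$. They are small on $[p,r']$, so $S(r')\neq S$.

Rackoff's argument now fills the places of $S$ at polynomial cost.

**Lemma 12.** *There is a constant $a$ with the following property. Let $r$ be early, let $R\subseteq S$, and let $\Theta\ge n$ be small. Then some bridge from $r$ to an early time has length at most $\Theta^a$, is $R$-firable from $M_r$, and leaves at least $\Theta$ tokens in each place of $R$.*

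### 4.2 Amplifiers

To bring the cost down to linear, we repeatedly turn $\Theta$ tokens into $\Theta^{3/2}$ tokens in $O(\Theta^{3/2})$ steps. We use words of constant size that are inserted at several different times.

**Definition 13.** A *gadget* at $u\in\mathbb N^{I'}$ is a tuple of words $g=(\kappa_0,\lambda_1,\kappa_1,\dots,\lambda_m,\kappa_m)$ such that $\Psi(\kappa_0\cdots\kappa_m)$ and all $\Psi(\lambda_i)$ lie in $\Lambda'$, and
$$g[\tau]=\kappa_0\lambda_1^{\tau}\kappa_1\cdots\lambda_m^{\tau}\kappa_m$$
is $I'$-firable from $u$ for all $\tau\in\mathbb N$. Its *gain* is $\sum_i\Delta(\lambda_i)$.

Let $X,W\subseteq S$ be disjoint, with $X\ne\emptyset$. An *$(X,W)$-amplifier* with *base* $u_1\cdots u_l$ is a sequence of gadgets $g_1,\dots,g_l$ at $u_1,\dots,u_l$ such that every gain vanishes on $W$ and the sum of the gains is positive on every place of $X$.

In the doubling phase of Example 2, the gadgets $(\varepsilon,t_1t_1,\varepsilon)$ at $\mathit{up}_1$ and $(\varepsilon,t_3t_3t_3,\varepsilon)$ at $\mathit{up}_2$ form an $(\{x,y\},\emptyset)$-amplifier. In general the words $\kappa_i$ are needed to connect the $\lambda_i$, and they may consume tokens from $W$.

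Higman's lemma [12] says that every set of words over $\mathbb N^{I'}$ has a finite subset such that each word of the set dominates a word of the subset. So for each $(X,W)$ we can fix finitely many *basic* amplifiers such that the base of every $(X,W)$-amplifier dominates the base of a basic one. The basic amplifiers are constant, since they depend only on the net and the frame.

The next lemma shows that growth in $\rho$ forces amplifiers to occur many times.

**Lemma 14.** *Let $r$ be early, let $\emptyset\ne R\subseteq S$, and let $1\le m\le(\log N)^{O(1)}$. There are a partition $R=X\cup W$, a basic $(X,W)$-amplifier with base $u_1\cdots u_l$, and early times $r\le s_1\le\dots\le s_{lm}$ whose markings on $I'$ dominate $(u_1\cdots u_l)^m$.*

*Proof.* Let $\beta$ be the total number of basic amplifiers. Let $E=n^b$ for a constant $b\geq1$ chosen below. Take a small $K_0\ge n$ that bounds the places of $R$ at time $r_0=r$. For $1\le i\le(\beta+1)m$, let
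$$K_i=K_0E^{(d+2)i},$$
and let $r_i$ be the first time after $r$ at which a place of $R$ holds at least $K_i$ tokens. The largest $K_i$ is small. By Observation 11, all $r_i$ exist and are early.

Call $[r_{i-1},r_i]$ a *window*. We show that in every window some markings on $I'$, taken in order of time, form the base of an $(X,W)$-amplifier for some partition of $R$. Every window then dominates the base of a basic amplifier. By the pigeonhole principle one basic amplifier serves $m$ windows, which proves the lemma.

*The partition.* At the start of the window, each place of $R$ holds at most $K_{i-1}E$ tokens. Among the $d+1$ numbers $K=K_{i-1}E^j$ with $1\le j\le d+1$, choose one such that no place of $R$ has its maximum over the window strictly between $K$ and $KE$. Let $W$ contain the places of $R$ with maximum at most $K$, and let $X$ contain those with maximum at least $KE$. The set $X$ is nonempty because $KE\le K_i$.

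*The graph.* Consider the graph whose vertices are the classes occurring in the window and whose edges are the steps of the window. Every walk is $I'$-firable from the marking of its first class. Every closed walk has its Parikh vector in $\Lambda'$. The window passes through at most $n$ strongly connected components, and stays in each for one contiguous *stretch*.

*Cycles with zero effect on $W$.* Fix $c\in X$, and stop the window at a time when $c$ holds at least $KE$ tokens. From each stretch of this prefix, erase simple cycles until fewer than $n$ steps remain. Below, the exponents in $n^{O(1)}$ depend only on the net, and not on $b$.

The places of $W$ stay between $0$ and $K$. So the cycles erased from one stretch have a total effect on $W$ of norm at most $d(K+en)$. By Lemma 3(a), after discarding $Kn^{O(1)}$ of them, they split into *groups* of $n^{O(1)}$ cycles, each group having zero effect on $W$. Over all stretches, at most $Kn^{O(1)}$ steps of the prefix belong to no group.

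*A positive combination.* The places of $X$ start with at most $K$ tokens and remain nonnegative. Hence the total effect $v$ of all groups, restricted to $X$, satisfies
$$|v^-|\le Kn^{O(1)}\qquad\text{and}\qquad v(c)\ge KE-Kn^{O(1)} .$$
Each group has an effect of norm $n^{O(1)}$. If $b$ is large enough, Lemma 3(b) yields a selection of groups whose total effect is nonnegative on $X$ and positive on $c$. Make such a selection for every $c\in X$, and take them all together, with multiplicities. The total effect is then positive on every place of $X$.

*The gadgets.* All cycles of a group lie in one component. For each component, take a closed walk that starts at the first class of its stretch and visits the starting vertices of all selected cycles of that component. Insert these cycles into the walk as the words $\lambda_i$. This is a gadget at the marking at the start of the stretch, and its gain vanishes on $W$. In order of time, these gadgets form the required amplifier. ∎

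**Lemma 15.** *There is a constant $\gamma_1$ with the following property. Let $r$ be early, let $R\subseteq S$, and let $\Theta,A$ be small with $n^2=O(\Theta)$ and $\Theta\le A=O(\Theta^{3/2})$. Then some bridge from $r$ to an early time has length at most $\gamma_1A$ and, from any marking with at least $\Theta$ tokens in each place of $R$, is $R$-firable and leaves at least $A$ tokens in each place of $R$.*

*Proof.* We use induction on $|R|$. For $R=\emptyset$ take the empty word. Otherwise let $\gamma'\ge1$ be a constant that works for all smaller sets, and put $A'=(1+e\gamma')A$.

Choose a constant $C\ge 1$ such that $C\ge e(l+h)$ whenever a basic amplifier has $l$ gadgets whose words have total length $h$. Let $\tau=\lceil\Theta^{0.6}\rceil$. Since $n^2=O(\Theta)$ and $n$ exceeds every constant,
$$4Cn\le\tau\le\Theta/(2C).$$
Let $A_i=(1+\frac1{8C})^i\,\Theta$, and let $m$ be least with $A_m\ge A'$. Then $1\le m=O(\log\Theta)$. Lemma 14 gives a partition $R=X\cup W$, a basic amplifier $g_1,\dots,g_l$, and $m$ consecutive occurrences of its base.

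We make one *pass* through each occurrence. Pass $i$, for $0\le i<m$, moves by short bridges to the $l$ times of its occurrence. At the $j$-th time it fires $g_j[\tau]$ exactly $b_i$ times, where $b_i=\lfloor A_i/(2C\tau)\rfloor\geq1$. Note that
$$A_i/(4C)\le b_i\tau\le A_i/(2C).$$
The concatenation of the passes is a bridge from $r$ to an early time.

*Places of $X$.* The length of pass $i$, multiplied by $e$, is at most $Cn+Cb_i\tau\le A_i$. So the pass is $X$-firable from $A_i$ tokens in each place. Its effect on each place of $X$ is at least
$$b_i\tau-Cb_i-Cn\ \ge\ b_i\tau/2\ \ge\ A_i/(8C).$$
Hence it leaves at least $A_{i+1}$ tokens. After all passes, each place of $X$ holds at least $A'$ tokens. The total length is at most $\sum_{i<m}A_i\le(8C+1)A'$.

*Places of $W$.* View the passes as a product of short bridges and words $g_j[\tau]$. Since gains vanish on $W$, the effect of $g_j[\tau]$ on $W$ does not depend on $\tau$. So the absolute effects of all factors on a place of $W$ add up to at most
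$$\sum_{i<m}(Cn+Cb_i)=O(n\log\Theta+A'/\tau)=O(\Theta^{0.9}).$$
Before and after each factor, every place of $W$ therefore holds at least $\Theta/2\ge C\tau$ tokens. This suffices to fire the next factor.

Finally, append the bridge given by the induction hypothesis for $W$, $\Theta/2$ and $A$. Its length is at most $\gamma'A$, so it is $X$-firable and leaves at least $A'-e\gamma'A=A$ tokens in each place of $X$. The total length is at most $\big((8C+1)(1+e\gamma')+\gamma'\big)A$. ∎

### 4.3 Proof of Proposition 10

We use induction on $|U|$. If $U=\emptyset$, a short bridge suffices. Otherwise take $S$, $q_1$ and $n$ as in Section 4.1.

We first fill $S$. Let $a$ be the constant of Lemma 12, and choose a constant $l\ge1$ with $a(2/3)^l\le1$. Let $B\ge n^{2(3/2)^l}$ be small and put $\Theta_i=B^{(2/3)^i}$, so that $\Theta_l\ge n^2$.

1. Starting at $p$, Lemma 12 puts $\Theta_l$ tokens in each place of $S$ in at most $\Theta_l^a\le B$ steps.
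2. Then $l$ applications of Lemma 15 raise this number to $\Theta_{l-1},\dots,\Theta_1$ and finally to $2B$. Each takes at most $2\gamma_1B$ steps.
3. A short bridge to $q_1$ removes at most $en\le B$ tokens from each place.

The result is a bridge from $p$ to $q_1$ for $(I',\Lambda')$, and hence also for $(I,\Lambda)$. Its length is at most $(2+2l\gamma_1)B$. It is $U$-firable from $M_p$, leaves at least $B$ tokens in each place of $S$, and leads to $M_{q_1}$ on $U\setminus S$.

The places of $U\setminus S$ are small at time $q_1$, and $[q_1,q]$ still contains $|U|-1$ of the given subintervals. The induction hypothesis for $[q_1,q]$ and $U\setminus S$ gives a constant $\gamma'$ and, for every sufficiently large small $B$, a bridge of length at most $\gamma'B$. Precede it by the bridge above, constructed for $(1+e\gamma')B$ instead of $B$. Then the second bridge is $S$-firable and leaves at least $B$ tokens in each place of $S$. ∎

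## 5 From the flow equation to a short run

We now prove Theorem 1. In zone $j$, bridges refer to the frame $(I_j,\Lambda_j)$. Fix the homogeneous solution of Proposition 9(b), and let $F_j$ be the set of loops occurring in $L_j$. Let $n\ge N$ be a small bound on the number of classes in each zone and on all small entries of the markings $M_{p_j}$.

**The two ends of a zone.** By Lemma 6(b), cut each recurrent zone $j$ into $2d+1$ consecutive $D_j$-recurrent parts. Every place outside $I_j$ is huge on every part.

Apply Proposition 10 to the first $d$ parts, with $U=P\setminus(I_j\cup H_{j-1})$. Apply it also to the last $d$ parts, with $U=P\setminus(I_j\cup H_j)$, after exchanging $\mathrm{pre}$ and $\mathrm{post}$ and reading $\rho$ backwards. This reversal preserves frames and thinness.

Choose one constant $\gamma$ and one small $B\ge n^2$ that suit all these applications. We obtain bridges $\alpha_j$ over the first $d$ parts and $\beta_j$ over the last $d$ parts, of length at most $\gamma B$, such that:

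- for $c\notin I_j\cup H_{j-1}$, the word $\alpha_j$ leads on $c$ from $M_{p_{j-1}}(c)$ to at least $B$;
- for $c\notin I_j\cup H_j$, the word $\beta_j$ leads on $c$ from some value at least $B$ to $M_{p_j}(c)$.

**The middle of a zone.** Let $m$ be a constant, chosen below. The middle part is $D_j$-recurrent. So it contains $m$ consecutive *rounds*, each of which has, for every $\lambda\in F_j$, a time at which $\lambda$ is $I_j$-firable. Joining these times by short bridges gives a bridge $\mu_j$ over the middle part, of length $O(mn)\le B$.

For a single-step zone, let $\mu_j$ be that step, and let $\alpha_j$ and $\beta_j$ be empty. In all cases $\alpha_j\mu_j\beta_j$ is a bridge over zone $j$ of length at most $(2\gamma+1)B$.

**Solving the flow equation.** Introduce integer unknowns $\xi_{j,\lambda}$ for $\lambda\in F_j$, and put
$$M^*_j=M+\sum_{i\le j}\Big(\Delta(\alpha_i\mu_i\beta_i)+\sum_{\lambda\in F_i}\xi_{i,\lambda}\,\Delta(\lambda)\Big).$$
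Consider the linear system
$$M^*_j(c)=M_{p_j}(c)\qquad\text{for all } j \text{ and all } c\notin H_j. \tag{1}$$

It has an integer solution. Indeed, $F_j$ generates $\Lambda_j$, so we can choose the unknowns such that
$$\Psi(\alpha_j\mu_j\beta_j)+\sum_{\lambda\in F_j}\xi_{j,\lambda}\Psi(\lambda)=\Psi(\rho[p_{j-1},p_j])\qquad\text{for all } j.$$

The matrix of (1) is constant and its right-hand side is $O(B)$. Fix a basis of the lattice spanned by its columns, and an integer preimage of each basis vector. Expanding the right-hand side in this basis gives an integer solution with entries $O(B)$.

Now add $K$ times the multiplicities of the homogeneous solution, for an integer $K$. This preserves (1), increases every unknown by at least $K$, and increases $M_j^*(c)$ by at least $K$ for $c\in H_j$. For a suitable $K=O(B)$, all unknowns are nonnegative and
$$M^*_j(c)\ge(1+e\gamma)B\quad\text{for } c\in H_j,\qquad\qquad \sum_{j,\lambda}\xi_{j,\lambda}|\lambda|\le C'B. \tag{2}$$
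The constant $C'$ does not depend on $m$, because neither the matrix nor the bound $(2\gamma+1)B$ does. We choose $m\ge4eC'$.

**The run.** Insert $\xi_{j,\lambda}$ copies of each $\lambda\in F_j$ into $\mu_j$, at the times reserved for $\lambda$. Distribute them so that the first $i$ rounds receive $\lfloor i\,\xi_{j,\lambda}/m\rfloor$ copies. Call the result $\mu'_j$, and let $\sigma_j=\alpha_j\mu'_j\beta_j$. Then $\Delta(\sigma_j)=M_j^*-M_{j-1}^*$. We check that $\sigma_j$ is firable from $M^*_{j-1}$.

On $I_j$, the vector $M^*_{j-1}$ agrees with $M_{p_{j-1}}$ by (1), and $\sigma_j$ is a bridge. So it remains to consider a place $c\notin I_j$. In a single-step zone we have $c\in H_{j-1}$, and (2) suffices. So let zone $j$ be recurrent.

The word $\alpha_j$ is $\{c\}$-firable from $M^*_{j-1}(c)$ and leads to a value $y\ge B$. This follows from (1) and the choice of $\alpha_j$ if $c\notin H_{j-1}$, and from (2) otherwise. Symmetrically, $\beta_j$ leads from a value $y'\ge B$ to $M^*_j(c)$. The effect of $\mu_j'$ on $c$ is $y'-y$.

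After $i$ rounds of $\mu'_j$, the value of $c$ is
$$\Big(1-\frac im\Big)y+\frac im\,y'\ \pm\ O(mn).$$
This is at least $B/2$, since $B\ge n^2$ and $m$ is constant. We count the final short bridge as part of the last round. Each round has length at most $C'B/m+O(mn)\le B/(2e)$, and is therefore $\{c\}$-firable. Hence $\sigma_j$ is firable from $M^*_{j-1}$.

We have $M_0^*=M$, and $M^*_z=M'$ because $H_z=\emptyset$. So $\sigma=\sigma_1\cdots\sigma_z$ leads from $M$ to $M'$. Each $\sigma_j$ is a bridge, so $\mathrm{vis}(\sigma)=\mathrm{vis}(\rho)$. Finally, $|\sigma|=O(B)$ is small. This contradicts the choice of the runs $\rho_k$ and proves Theorem 1. ∎

## 6 The complexity of fixed nets

**Corollary 16.** *For every Petri net, reachability between two given markings is in PSPACE if the markings are written in binary, and is decidable in polylogarithmic space if they are written in unary. For some net, the binary problem is PSPACE-complete.*

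*Proof.* Apply Theorem 1 with all transitions hidden. If $M'$ is reachable from $M$, then it is reachable by a run whose markings have $(\log N)^{O(1)}$ bits. A nondeterministic machine guesses this run step by step and stores only the current marking. Both upper bounds follow from Savitch's theorem [23].

By [6], there is a fixed VASS with five counters whose reachability problem, with configurations in binary, is PSPACE-hard. A VASS becomes a Petri net by adding one place for each control state. ∎

A *Petri net language* [11] is given by a net, an initial marking, a finite set of final markings, and a labelling of each transition by a letter or by the empty word. It consists of the labels of the runs from the initial marking to a final one.

**Corollary 17.** *Every Petri net language is decidable in polylogarithmic space. In particular, it is deterministic context-sensitive.*

*Proof.* Declare visible the transitions labelled by a letter. By Theorem 1, every accepted word of length $\ell$ has an accepting run whose markings have $(\log(\ell+4))^{O(1)}$ bits. Guess this run while reading the input, and apply Savitch's theorem. ∎

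## 7 Conclusion and further work

We have shown that shortest runs in a fixed Petri net have quasi-polynomial length. Fixed-net reachability is therefore in PSPACE, which matches the known lower bound. The proof uses the flow equation of a constant number of zones, together with the fact that large places can be filled and emptied at linear cost.

Two questions remain. The first is Jecker's linear bound, or even a polynomial one. The only step that needs more than polynomial growth is Lemma 14, where each window spans a polynomial factor but yields an amplifier with only a constant factor of growth. The second is the dependence of the exponent in Theorem 1 on the net, about which our proof gives no information. By Ackermann-hardness, it has no primitive recursive bound in the size of the net.

## A Missing proofs of Section 2

*Proof of Lemma 3.* We use the Steinitz lemma in the following form [10]: for any norm on $\mathbb R^m$, vectors of norm at most $h$ with sum zero can be ordered so that all partial sums have norm at most $mh$. We apply it to the maximum norm. If a zero-sum multiset has more than $Z$ vectors, then two of the first $Z+1$ partial sums, counting the empty one, coincide. So a nonempty proper sub-multiset has sum zero. By induction, every zero-sum multiset splits into zero-sum groups of at most $Z$ vectors.

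Add to the given multiset $|v|$ signed unit vectors with sum $-v$, and split the result in this way. At most $|v|$ groups contain an added vector. Discarding these groups proves (a).

For (b), exactly $|v^-|$ of the added vectors are positive. The groups containing one of them have at most $Z|v^-|$ elements in total. There are $v(c)>Z|v^-|$ added copies of the negative unit vector of coordinate $c$. So some group contains such a copy and no positive added vector. The original vectors of this group have the required sum. ∎

## B Missing proofs of Section 3

*Proof of Lemma 6(b).* Enumerate the constant words over $D$ as $v_1,v_2,\dots$. For each index $k$, let $i(k)$ be the largest $i\le k$ such that the trace dominates $(v_1\cdots v_i)^m$, or $0$ if there is none. Cut the interval between the $m$ copies. For every constant $i$, recurrence gives $i(k)\ge i$ on a set of indices in the ultrafilter. Hence the trace of each part dominates every $v_i$. ∎

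## C Missing proofs of Section 4

*Proof of Lemma 12.* We use induction on $|R|$. For $R=\emptyset$ take the empty word. Otherwise let $a'$ work for all smaller sets, and put $K=\Theta+e\Theta^{a'}$. By Observation 11, there is a first time $r'\ge r$ at which some $c\in R$ holds at least $K$ tokens, and $r'$ is early.

From $r$ until just before $r'$, the pair formed by the class and the marking on $R$ takes at most $n(K+1)^d$ values. Delete factors between times at which this pair is equal. This gives a bridge from $r$ to $r'$ of length at most $n(K+1)^d$, which is $R$-firable from $M_r$ and leads to $M_{r'}$ on $R$.

Append the bridge given by the induction hypothesis for $r'$ and $R\setminus\{c\}$. Its length is at most $\Theta^{a'}$, so it is $\{c\}$-firable and leaves at least $\Theta$ tokens in $c$. Since $\Theta\ge n$, the total length is at most $\Theta^a$ for a constant $a$ that depends only on $a'$ and $d$. ∎
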